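\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\fc{{\mathfrak c}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Mod}{mod}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title[Rigidity of CLE carpets]{On quasisymmetric rigidity of\\ conformal loop ensemble carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
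We prove that the carpet of the conformal loop ensemble ${\rm CLE}_\kappa$ is quasisymmetrically rigid for every $\kappa\in(8/3,4]$. Almost surely, it has no quasisymmetric self-map other than the identity, and it is not quasisymmetrically equivalent to an independent sample. Both statements also hold for bi-H\"older maps whose exponent exceeds half the dimension of the carpet.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

\noindent
M.~Bonk and S.~Merenkov~\cite{BM13,BM20} showed that the only quasisymmetries of a standard square Sierpi\'nski carpet are its isometries, and that different standard carpets are quasisymmetrically inequivalent. Random conformal geometry has standard carpets of its own, for which the same problem arises.

\begin{question}\label{Q:Main}
Can the carpet of a conformal loop ensemble have a quasisymmetric self-map other than the identity? Can two independent such carpets be quasisymmetrically equivalent?
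\end{question}

For the Brownian sphere, the two corresponding questions were recently answered in the negative by J.~Miller and Y.~Tian~\cite{MT26}. To our knowledge, Question~\ref{Q:Main} has remained open for every value of the parameter. We settle it for the whole range in which the ensemble defines a Sierpi\'nski carpet.

Let us fix the terminology. For $8/3<\kappa\le4$, the \emph{conformal loop ensemble} ${\rm CLE}_\kappa$ is a random countable collection $\Gamma$ of disjoint, non-nested Jordan curves, or \emph{loops}, in the unit disk $\D$; see~\cite{SW12}. Almost surely, their diameters tend to $0$ and any given point of $\D$ is surrounded by one of them. Let $D_k,\ k\ge1$, be the interiors of the loops, let $D_0$ be the complement of $\overline\D$ in the sphere, and put $C_k=\partial D_k$. The residual set
$$
S=\overline\D\setminus\bigcup_{k\ge1}D_k
$$
is the ${\rm CLE}_\kappa$ \emph{carpet}. It has zero area by Fubini's theorem, and by Whyburn's theorem~\cite{Wh58} it is homeomorphic to the standard Sierpi\'nski carpet. The curves $C_k,\ k\ge0$, are its \emph{peripheral circles}. They are the only Jordan curves in $S$ that do not separate $S$, so homeomorphisms of carpets take peripheral circles to peripheral circles.

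\begin{definition}
A homeomorphism $f$ between metric spaces is quasisymmetric if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$$
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le\eta\left(\frac{|x-y|}{|x-z|}\right)\quad\text{whenever }x\ne z.
$$
It is $\beta$-bi-H\"older if $f$ and $f^{-1}$ are H\"older continuous with exponent $\beta\le1$. A homeomorphism of carpets has one of these properties locally off a finite set of peripheral circles if each point outside these circles has a neighborhood on which it has the property.
\end{definition}

Our answer to Question~\ref{Q:Main} reads as follows.

\begin{theorem}\label{T:Main}
Let $\kappa,\kappa'\in(8/3,4]$, and let $S$ and $S'$ be independent ${\rm CLE}_\kappa$ and ${\rm CLE}_{\kappa'}$ carpets. Then, almost surely,

\noindent
{\rm (1)} the identity is the only quasisymmetric map of $S$ onto itself, and

\noindent
{\rm (2)} there is no quasisymmetric map of $S$ onto $S'$.
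\end{theorem}

We prove a stronger statement. It involves the number
$$
d_\kappa=1+\frac2\kappa+\frac{3\kappa}{32}<2,
$$
which is the dimension of the carpet; see~\cite{SSW09,SW12}.

\begin{theorem}\label{T:General}
Theorem~\ref{T:Main} holds for each of the following classes of homeomorphisms in place of quasisymmetric maps:

\noindent
{\rm (a)} those that are locally quasisymmetric off finitely many peripheral circles;

\noindent
{\rm (b)} those that are locally $\beta$-bi-H\"older off finitely many peripheral circles, where $\beta>d_\kappa/2$ in {\rm (1)} and $\beta>\max\{d_\kappa,d_{\kappa'}\}/2$ in {\rm (2)}.
\end{theorem}

For ${\rm CLE}_4$, for instance, any exponent $\beta>15/16$ is allowed. Filling every loop with a conformal image of an independent ensemble, and iterating, produces the \emph{nested} ${\rm CLE}_\kappa$.

\begin{corollary}\label{C:Nested}
Let $\kappa\in(8/3,4]$. Almost surely, the identity is the only quasiconformal homeomorphism of $\D$ that permutes the loops of the nested ${\rm CLE}_\kappa$.
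\end{corollary}

Some regularity of the maps is necessary, since any two samples are homeomorphic and each has uncountably many self-homeomorphisms. Independence is needed in (2), because a rotated copy of $S$ has the same law as $S$. Our maps are defined on the whole carpet, and we do not treat maps between proper open subsets.

The rigidity proofs for deterministic carpets in~\cite{BKM09,BM13,BLM16,BM20} extend the given map to a quasiconformal map of the sphere. This step uses uniform control of the shapes of the peripheral circles, which is not available for CLE. The proof in~\cite{MT26} uses differentiability almost everywhere, which gives no information on a set of zero area. For CLE carpets, the closest earlier work concerns uniformization: D.~Ntalampekos~\cite{Nt23}, answering a question of S.~Rohde and B.~Werness, parametrized them by disk packings; see also~\cite{DM25}. We do not use uniformization.

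Our method comes from Merenkov's proof~\cite{Me24} that $\mathcal C^1$-diffeomorphisms of closed surfaces of positive genus cannot permute a dense collection of wandering domains with bounded geometry. There, one considers an extremal problem for weights on the complementary domains, namely O.~Schramm's transboundary modulus~\cite{Sch95}, which the map has to respect. A contradiction then comes from a convex combination of two mass distributions that gains to first order and loses only to second order. Here, a map between carpets forces two transboundary moduli to be equal. We deform the ensemble, without changing its law, by letting one complementary domain grow. The convex combination shows that the first modulus strictly increases. The second one is set up so that the growing domain carries no weight, and so it cannot increase. Equality therefore has probability zero.

Section~\ref{S:CLE} collects the facts about CLE that we need and estimates the diameters of the loops. In Section~\ref{S:TM} we define a transboundary modulus that is invariant under maps given on the carpet alone, and prove that it is positive and finite. Section~\ref{S:Expl} describes the deformation and its effect on the modulus. Maps between independent carpets are ruled out in Section~\ref{S:Ind}, and non-trivial self-maps in Section~\ref{S:Self}.

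\section{Conformal loop ensembles}\label{S:CLE}

\noindent
We write $B(z,r)$ for the open disk with center $z$ and radius $r$, and $C(z)$ for the loop of $\Gamma$ that surrounds $z\in\D$. We also put $C(\infty)=C_0$. The following facts will be used.

\smallskip\noindent
\emph{Conformal restriction}~\cite[Section~2.1]{SW12}. The law of $\Gamma$ is invariant under the M\"obius transformations of $\D$, and so it defines ${\rm CLE}_\kappa$ in every proper simply connected subdomain of $\C$. Let $U\subset\D$ be a simply connected domain, and let $U^*$ be obtained from $U$ by removing all $\overline{D_k}$ with $C_k\not\subset U$. Given $U^*$, the loops contained in $U$ form independent copies of ${\rm CLE}_\kappa$ in the components of $U^*$.

\smallskip\noindent
\emph{Loop soups}~\cite[Theorems~1.5, 1.6]{SW12}. Let $\mathcal L$ be the Brownian loop soup in the plane with intensity $(3\kappa-8)(6-\kappa)/(2\kappa)$. It is a Poisson process of loops that is invariant under similarities. Let $\mathcal L_U$ consist of its loops contained in $U$. A \emph{chain} is a finite sequence of loops in which consecutive members intersect, and a \emph{cluster} is a maximal family any two members of which are joined by a chain. If $U$ is a disk or a half-plane, the outer boundaries of the outermost clusters of $\mathcal L_U$ form a ${\rm CLE}_\kappa$ in $U$, and every cluster lies in the closed region bounded by one of them.

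\smallskip\noindent
\emph{Conformal radii}~\cite[Theorem~1]{SSW09}. If $R$ is the conformal radius at $0$ of the interior of $C(0)$, then $\E[R^{-\alpha}]<\infty$ for $0<\alpha<2-d_\kappa$. By M\"obius invariance, the Koebe one-quarter theorem and Markov's inequality, for every such $\alpha$ there is $K_\alpha$ with
\begin{equation}\label{E:Arm}
\PP\left(\dist(z,S)\le\epsilon\right)\le K_\alpha\left(\frac{\epsilon}{1-|z|}\right)^{\alpha},\quad z\in\D,\ \epsilon>0.
\end{equation}

The case $s=2$ of the next lemma is an unpublished result of Rohde and Werness; see~\cite{Nt23,DM25}. We give a proof because we also need exponents below $2$.

\begin{lemma}\label{L:Diam}
Almost surely, $\sum_k\diam(C_k)^s<\infty$ for all $s>d_\kappa$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the right half-plane, and let $p(\theta)$ be the probability that a chain of $\mathcal L_\Pi$ meets both $B(0,\theta)$ and the complement of $\overline{B(0,1/4)}$. The closed regions bounded by the CLE loops in $\Pi$ do not contain $0$, and their spherical diameters tend to $0$. Hence $p(\theta)\to0$ as $\theta\to0$. Fix $\theta<1/8$ with $p(\theta)\le1/2$.

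Realize $\Gamma$ by means of $\mathcal L_\D$, and let $\epsilon=2^{-n},\ n\ge0$. For $y$ in the grid $(\theta\epsilon/4)\Z^2$, let $M_y$ be the largest number of chains of $\mathcal L_{y+\Pi}$, no two with a loop in common, that meet both $B(y,\theta\epsilon)$ and the complement of $\overline{B(y,\epsilon/4)}$. The van den Berg--Kesten inequality for Poisson processes~\cite{vdB96} bounds the probability that increasing events occur disjointly by the product of their probabilities. We apply it to the finite process of loops in $B(y,1/\delta)$ with diameter greater than $\delta$, and let $\delta\to0$. This gives $\PP(M_y\ge m)\le2^{-m}$. So all moments of $M_y$ are bounded, uniformly in $y$ and $\epsilon$.

Let $C\in\Gamma$ satisfy $\epsilon\le\diam C<2\epsilon$, and let $x$ be a leftmost point of $C$. Assign to $C$ a grid point $y$ with ${\rm Re}\,y<{\rm Re}\,x$ and $|x-y|<\theta\epsilon$. The cluster whose outer boundary is $C$ lies in $y+\Pi$, and its closure contains $C$. Therefore it contains a chain of the type counted by $M_y$. Different loops $C$ come from different clusters, and $\dist(y,S)\le\epsilon$. Thus the number $n_\epsilon$ of such loops satisfies
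$$
n_\epsilon\le\sum_{|y|\le1+\epsilon}M_y\,\mathbf 1_{\{\dist(y,S)\le\epsilon\}}.
$$
Let $0<\alpha<2-d_\kappa$, and note that $\alpha<1$. H\"older's inequality and~\eqref{E:Arm}, used with a slightly larger exponent, give
$$
\E[n_\epsilon]\le K\sum_{|y|\le1+\epsilon}\left(\frac{\epsilon}{\max\{\epsilon,1-|y|\}}\right)^\alpha\le K'\epsilon^{\alpha-2},
$$
with $K,K'$ independent of $\epsilon$. Summing over $n$, we see that $\sum_k\diam(C_k)^s$ has finite expectation whenever $s>2-\alpha$.
\end{proof}

\section{Transboundary modulus}\label{S:TM}

\noindent
Transboundary modulus is usually defined by curves in the ambient surface~\cite{Sch95,Bo11,BM13,Me24}. Our maps do not act on such curves. We therefore use mass distributions given by oscillations of functions on the carpet, as in the potential theory of~\cite{Nt20}. The functions are taken from a quasisymmetrically invariant class, in the spirit of~\cite{BP03}. The class below is a variant of J.~Mal\'y's functions of bounded $2$-variation~\cite{Ma99}.

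\begin{definition}\label{D:Var}
A real function $u$ on a metric space $X$ has bounded quadratic variation if there are $\lambda\ge1$ and $M\ge0$ such that
$$
\sum_j|u(x_j)-u(y_j)|^2\le M
$$
for every finite family of pairs $x_j\ne y_j$ in $X$ that satisfies $\lambda|x_j-y_j|\le|x_i-x_j|$ for all $i\ne j$.
\end{definition}

Such functions form a vector space. Lipschitz functions on a bounded planar set belong to it, because the disks $B(x_j,|x_j-y_j|/2)$ are disjoint. If $f$ is quasisymmetric and $u$ has bounded quadratic variation with parameter $\lambda$, then so does $u\circ f$, with any parameter $\lambda'\geq1$ such that $\eta(1/\lambda')\le1/\lambda$.

Let $S$ be a metric space homeomorphic to the Sierpi\'nski carpet. A \emph{condenser} in $S$ is a triple $\fc=(A,B,N)$, where $A$ and $B$ are distinct peripheral circles and $N$ is a finite, possibly empty, set of other peripheral circles. We say that $A$, $B$ and the members of $N$ \emph{occur} in $\fc$. There are countably many condensers in $S$. Let $S_N$ denote $S$ with the circles of $N$ removed.

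A \emph{test function} for $\fc$ is a continuous function $u\colon S_N\to[0,1]$ that equals $0$ near $A$, equals $1$ near $B$, and locally has bounded quadratic variation. It defines the \emph{mass distribution}
$$
\rho_u(C)=\osc(u,C)=\max_Cu-\min_Cu
$$
on the peripheral circles $C\notin N$. We put
$$
\mass(\rho_u)=\sum_{C\notin N}\rho_u(C)^2,\qquad \Mod^V(\fc)=\inf_u\mass(\rho_u).
$$
The circles of $N$ thus carry no weight. If $S$ is planar, we define $\Mod^L(\fc)$ in the same way, using only locally Lipschitz test functions. We write $\Mod$ in statements that hold for each of the two moduli.

We first show that these quantities are non-degenerate.

\begin{proposition}\label{P:PosFin}
Let $S\subset\C$ be a carpet of zero area whose peripheral circles $C_k=\partial D_k$ satisfy $\sum_k\diam(C_k)^2<\infty$. Then $0<\Mod(\fc)<\infty$ for every condenser $\fc$ in $S$.
\end{proposition}

The lower bound rests on the following form of absolute continuity.

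\begin{lemma}\label{L:Null}
Let $X\subset\C$ be a compact set of zero area. Let $\psi$ be a real Lipschitz function on $X$, and let $u$ be a continuous function on $X$ that locally has bounded quadratic variation. Then $u(\psi^{-1}(s))$ has zero length for almost every $s$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many relatively open sets on which $u$ satisfies Definition~\ref{D:Var}, with common constants $\lambda$ and $M$. For small $\delta>0$, let $x_1,\dots,x_n$ be a maximal $\delta$-separated subset of $X$, and let $X_j=X\cap\overline{B(x_j,\delta)}$. These sets cover $X$, and each lies in one of the chosen open sets. The indices can be divided into a number of groups, bounded independently of $\delta$, such that within a group the points $x_j$ are $\lambda\delta$-separated and the sets $X_j$ lie in the same open set. Choosing $y_j\in X_j$ to maximize $|u(y_j)-u(x_j)|$, we obtain
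$$
\sum_j\osc(u,X_j)^2\le M',
$$
with $M'$ independent of $\delta$.

The disks $B(x_j,\delta/2)$ are disjoint and lie in the $\delta$-neighborhood of $X$. Hence $n\delta^2\to0$ as $\delta\to0$. If $\psi$ is $L$-Lipschitz, the area of the compact set $(\psi,u)(X)$ is at most
$$
\sum_j2L\delta\,\osc(u,X_j)\le2L\left(M'n\delta^2\right)^{1/2}.
$$
So this area is zero, and Fubini's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:PosFin}]
A Lipschitz test function has finite mass, and so $\Mod^V(\fc)\le\Mod^L(\fc)<\infty$.

Let $\fc=(A,B,N)$. The closed complementary domains bounded by the circles of $N$ are finitely many disjoint closed Jordan regions, so they do not separate the sphere. Hence there is a smooth embedding $\varphi\colon[0,1]^2\to\C$ whose image $R$ avoids these regions, and which takes $\{0\}\times[0,1]$ and $\{1\}\times[0,1]$ into the complementary domains bounded by $A$ and $B$, respectively. The second coordinate $\psi$ of $\varphi^{-1}$ is $L$-Lipschitz on $R$ for some $L$. Let $\gamma_s=\psi^{-1}(s),\ 0\le s\le1$.

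Let $u$ be a test function. For each $C_k\notin N$, extend $u|_{C_k}$ continuously to $\overline{D_k}$ without enlarging its range. Since the diameters tend to $0$, the extended function is continuous on $R$. It takes every value in $[0,1]$ on $\gamma_s$. A domain $D_k$ meets $\gamma_s$ only if $C_k$ does, and therefore
$$
[0,1]\subset u(S\cap\gamma_s)\cup\bigcup_{k\colon C_k\cap\gamma_s\ne\emptyset}u(C_k).
$$
Lemma~\ref{L:Null}, applied to $X=S\cap R$, now gives
$$
\sum_{k\colon C_k\cap\gamma_s\ne\emptyset}\rho_u(C_k)\ge1\quad\text{for almost every }s.
$$
In other words, $\rho_u$ is admissible for the curves $\gamma_s$ in the transboundary sense. The set of $s$ for which $\gamma_s$ meets $C_k$ has length at most $L\diam(C_k)$. Integrating in $s$, we get
$$
1\le L\sum_{C_k\notin N}\rho_u(C_k)\diam(C_k)\le L\,\mass(\rho_u)^{1/2}\Big(\sum_k\diam(C_k)^2\Big)^{1/2}.
$$
This bounds $\mass(\rho_u)$ from below, independently of $u$.
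\end{proof}

We close the section with the invariance properties of the two moduli. If $f\colon S\to S'$ is a homeomorphism, we write $f(\fc)=(f(A),f(B),f(N))$.

\begin{lemma}\label{L:Inv}
Let $f\colon S\to S'$ be a homeomorphism of metric carpets, and let $\fc$ be a condenser in $S$. In each item, $f$ is assumed to have the stated property locally off the circles that occur in $\fc$.

\noindent
{\rm (a)} If $f$ is quasisymmetric, then $\Mod^V(f(\fc))=\Mod^V(\fc)$.

\noindent
{\rm (b)} If $S$ and $S'$ are planar and $f$ is bi-Lipschitz, then $\Mod(f(\fc))=\Mod(\fc)$.

\noindent
{\rm (c)} If $S$ and $S'$ are planar, $f$ is $\beta$-bi-H\"older, and $\sum_C\diam(C)^{2\beta}<\infty$ for both carpets, then $\Mod^L(f(\fc))=\Mod^L(\fc)$.
\end{lemma}

\begin{proof}
The assumptions are symmetric in $f$ and $f^{-1}$, so it is enough to bound the modulus of $\fc$ by that of $f(\fc)$. Let $u$ be a test function for $f(\fc)$ of the relevant class, and let $w=u\circ f$. Then $w$ is constant near $A$ and near $B$, and $\rho_w(C)=\rho_u(f(C))$ for all $C\notin N$. In cases (a) and (b), $w$ is a test function of the same class, and we are done.

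In case (c), $w$ is locally $\beta$-H\"older on $S_N$. Let $\{\phi_j\}_{j\ge1}$ be a locally finite Lipschitz partition of unity on $S_N$ with compact supports. Each function $\phi_jw$, extended by $0$, is $\beta$-H\"older on $S$. Extend it to a bounded non-negative $\beta$-H\"older function $h_j$ on $\C$, and put
$$
h_{j,n}(x)=\inf_{y\in\C}\left(h_j(x+y)+n|y|\right).
$$
These functions are Lipschitz and satisfy $0\le h_{j,n}\le h_j$. They have the H\"older bound of $h_j$, and they converge to $h_j$ uniformly as $n\to\infty$. By dominated convergence, $\sum_C\osc(h_j-h_{j,n},C)^2\to0$.

Given $0<\epsilon<1$, choose $n_j$ so that both the square root of this sum and $\sup|h_j-h_{j,n_j}|$ are at most $\epsilon2^{-j}$. Then $\tilde w=\sum_jh_{j,n_j}$ is locally Lipschitz on $S_N$, and
$$
w-\epsilon\le\tilde w\le w,\qquad \mass(\rho_{\tilde w})^{1/2}\le\mass(\rho_u)^{1/2}+\epsilon.
$$
Hence $\min\{1,\tilde w/(1-\epsilon)\}$ is a locally Lipschitz test function for $\fc$. Letting $\epsilon\to0$ gives the required bound.
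\end{proof}

\section{Exploration from the boundary}\label{S:Expl}

\noindent
From now on, $S$ is the carpet of a ${\rm CLE}_\kappa$ $\Gamma$. By Lemma~\ref{L:Diam}, it almost surely satisfies the assumptions of Proposition~\ref{P:PosFin}.

Fix a countable dense set $Z\subset\D$. We identify $\Gamma$ with the sequence $(C(z))_{z\in Z}$. This is a point of a compact metric space $\Omega$, the product of countably many copies of the space of non-empty compact subsets of $\overline\D$ with the Hausdorff metric. Every condenser in $S$ is described by a \emph{label}, that is, a finite list of points of $Z\cup\{\infty\}$ that names its circles. There are countably many labels.

For a fixed label, the modulus of the corresponding condenser, when there is one, is a universally measurable function on $\Omega$. To see this, code a test function by a sequence of continuous functions on $\overline\D$, the $n$th of which agrees with it at the points of $S$ at distance at least $1/n$ from the circles of $N$. Being a test function of mass less than $s$ is a Borel condition on the pair formed by the ensemble and the code. Hence the set where the modulus is less than $s$ is analytic.

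We now define the deformation. The radius $r<1$ will range over a fixed sequence that increases to $1$. Let $U=B(0,r)$, and suppose first that $0\in U^*$. The component $H_r$ of $U^*$ that contains $0$ is simply connected, since the complement of $U^*$ is connected. Each $\overline{D_k}$ is either contained in $H_r$ or disjoint from it. Let $g_r\colon H_r\to\D$ be the conformal map with $g_r(0)=0$ and $g_r'(0)>0$, and let
$$
\Gamma_r=\{g_r(C)\colon C\in\Gamma,\ C\subset H_r\}.
$$
If $0\notin U^*$, let $\Gamma_r$ be an independent ${\rm CLE}_\kappa$. By conformal restriction, $\Gamma_r$ has the same law as $\Gamma$. We denote its carpet by $S_r$. When $0\in U^*$, we have $S_r\cap\D=g_r(S\cap H_r)$.

The loops that meet a given compact subset of $\D$ have a relatively compact union in $\D$, because their diameters tend to $0$. It follows that every compact subset of $\D$ lies in $H_r$ when $r$ is close to $1$. By the Carath\'eodory kernel theorem, $g_r$ tends to the identity locally uniformly. So, for each $z\in Z$ and $r$ close to $1$, the loop of $\Gamma_r$ around $z$ is $g_r(C(z))$. In particular,
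\begin{equation}\label{E:Conv}
\Gamma_r\to\Gamma\quad\text{in }\Omega\text{ as }r\to1,\text{ almost surely}.
\end{equation}

Let $\fc$ be a condenser in $S$. For $r$ close to $1$, let $\fc_r$ be the condenser in $S_r$ obtained by applying $g_r$ to the loops that occur in $\fc$, and keeping the unit circle $C_0$ if it occurs. Any given label of $\fc$ is also a label of $\fc_r$ when $r$ is close enough to $1$.

The next lemma is the heart of the argument. Its first part is a form of the series law, and we prove it by the perturbation used in~\cite[Section~7]{Me24}.

\begin{lemma}\label{L:Mono}
Almost surely, the following holds for every condenser $\fc=(A,B,N)$ in $S$ and all $r$ sufficiently close to $1$.

\noindent
{\rm (a)} If $A=C_0$, then $\Mod(\fc_r)>\Mod(\fc)$.

\noindent
{\rm (b)} If $C_0\in N$, then $\Mod(\fc_r)\le\Mod(\fc)$.
\end{lemma}

\begin{proof}
Take $r$ so close to $1$ that $H_r$ contains all the loops that occur in $\fc$. Since $g_r$ is locally bi-Lipschitz, it preserves both classes of functions.

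(a) Let $u$ be a test function for $\fc_r$. It vanishes near the unit circle, so $u\circ g_r$ vanishes outside a compact subset of $H_r$. Its extension $w$ by $0$ is a test function for $\fc$. The distribution $\rho_w$ is supported on the loops contained in $H_r$, and $\mass(\rho_w)=\mass(\rho_u)$.

Let $v$ be a Lipschitz function with values in $[0,1]$ that equals $1$ on $B(0,r)$ and vanishes near $C_0$. The distribution $\rho_v$ has finite mass, and it vanishes on the loops contained in $H_r$. For $0\le t\le1$, the function $(1-t)w+tv$ is a test function for $\fc$. On each peripheral circle at least one of $w$ and $v$ is constant, so its mass distribution is $(1-t)\rho_w+t\rho_v$, and the two terms have disjoint supports. Taking the infimum over $u$, we obtain
$$
\Mod(\fc)\le(1-t)^2\Mod(\fc_r)+t^2\mass(\rho_v).
$$
By Proposition~\ref{P:PosFin}, applied to $S_r$, we have $0<\Mod(\fc_r)<\infty$. Hence the right side is less than $\Mod(\fc_r)$ for small $t>0$.

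(b) Let $u$ be a test function for $\fc$. A test function for $\fc_r$ does not have to be defined on the unit circle, and so $u\circ g_r^{-1}$ is one. Its mass is the sum of $\rho_u(C)^2$ over the loops $C\notin N$ that lie in $H_r$. This is at most $\mass(\rho_u)$.
\end{proof}

The following standard consequence of the regularity of measures turns this monotonicity into statements about probabilities.

\begin{lemma}\label{L:Zero}
Let $\mathcal A\subset\Omega$ be universally measurable. Suppose that, almost surely on the event $\Gamma\in\mathcal A$, we have $\Gamma_r\notin\mathcal A$ for all $r$ sufficiently close to $1$. Then $\PP(\Gamma\in\mathcal A)=0$.
\end{lemma}

\begin{proof}
Given $\epsilon>0$, choose compact sets $\mathcal K\subset\mathcal A$ and $\mathcal K'\subset\Omega\setminus\mathcal A$ with $\PP(\Gamma\notin\mathcal K\cup\mathcal K')<\epsilon$. There is $\delta>0$ such that each point of $\mathcal K$ is at distance at least $\delta$ from each point of $\mathcal K'$. Since $\Gamma_r$ and $\Gamma$ have the same law,
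$$
\PP(\Gamma\in\mathcal A,\ \Gamma_r\notin\mathcal A)\le2\epsilon+\PP\left(\dist(\Gamma,\Gamma_r)\ge\delta\right).
$$
As $r\to1$, the left side tends to $\PP(\Gamma\in\mathcal A)$ by assumption, and the last term tends to $0$ by~\eqref{E:Conv}.
\end{proof}

\begin{proposition}\label{P:Distinct}
{\rm (a)} For each $s\in[0,\infty]$, almost surely no condenser $(C_0,B,N)$ in $S$ has modulus $s$.

\noindent
{\rm (b)} Almost surely, $\Mod(\fc)\ne\Mod(\fc')$ for all condensers $\fc=(C_0,B,N)$ and $\fc'=(A',B',N')$ in $S$ with $C_0\in N'$.
\end{proposition}

\begin{proof}
It is enough to consider fixed labels. For (b), let $\mathcal A$ be the set of ensembles for which the two labels define condensers of the stated form and of equal modulus. If $\Gamma\in\mathcal A$ and $r$ is close to $1$, then the same labels define $\fc_r$ and $\fc'_r$ in $S_r$, and Lemma~\ref{L:Mono} gives
$$
\Mod(\fc_r)>\Mod(\fc)=\Mod(\fc')\ge\Mod(\fc'_r).
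$$
Thus $\Gamma_r\notin\mathcal A$, and Lemma~\ref{L:Zero} applies. Part (a) is proved in the same way, with the constant $s$ in place of $\Mod(\fc')$ and $\Mod(\fc_r')$.
\end{proof}

\section{Independent carpets}\label{S:Ind}

\noindent
We now prove assertion (2) for both classes of maps in Theorem~\ref{T:General}. Here and in the next section, $\Mod$ stands for $\Mod^V$ in the case of class (a) and for $\Mod^L$ in the case of class (b). By Lemma~\ref{L:Diam}, the bound on $\beta$ in Theorem~\ref{T:General} guarantees the summability required in Lemma~\ref{L:Inv}(c).

The moduli of the condensers in $S'$ form a countable set $\Sigma$, which is independent of $S$. By Proposition~\ref{P:Distinct}(a) and Fubini's theorem, almost surely no condenser $(C_0,B,N)$ in $S$ has its modulus in $\Sigma$.

Suppose that $f\colon S\to S'$ belongs to one of the two classes, and let $\mathcal X$ be its finite set of exceptional circles. Put $N=\mathcal X\setminus\{C_0\}$, choose a loop $B\notin N$, and let $\fc=(C_0,B,N)$. Lemma~\ref{L:Inv} gives $\Mod(\fc)=\Mod(f(\fc))\in\Sigma$, a contradiction.\qed

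\begin{remark}
Lemma~\ref{L:Inv}{\rm (a)} does not require $S'$ to be planar. The same argument therefore shows that, for every fixed metric space $X$, the carpet $S$ is almost surely not quasisymmetrically equivalent to $X$.
\end{remark}

\section{Self-maps}\label{S:Self}

\noindent
Proposition~\ref{P:Distinct}(b) singles out the unit circle. To deal with self-maps, we need the same statement for every peripheral circle. We obtain it from the nested ${\rm CLE}_\kappa$ in the whole plane, which is the limit of nested ensembles in domains that exhaust $\C$.

The loops of this ensemble that surround $0$ form a two-sided nested sequence, which accumulates only at $0$ and $\infty$. For $R>0$, let $\gamma^R$ be the outermost of them that is contained in $B(0,R)$. Given $\gamma^R$, the loops inside it form a nested ${\rm CLE}_\kappa$ in its interior. For these facts and the next theorem, see the paper of A.~Kemppainen and W.~Werner~\cite{KW16}.

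\begin{theorem}[{\cite[Theorem~1]{KW16}}]\label{T:KW}
For $\kappa\in(8/3,4]$, the law of the nested ${\rm CLE}_\kappa$ in the whole plane is invariant under $z\mapsto1/z$.
\end{theorem}

\begin{proposition}\label{P:Reroot}
Almost surely, $\Mod(\fc)\ne\Mod(\fc')$ for all condensers $\fc=(A,B,N)$ and $\fc'=(A',B',N')$ in $S$ such that $A\in N'$ and $C_0$ occurs in both.
\end{proposition}

\begin{proof}
The case $A=C_0$ is Proposition~\ref{P:Distinct}(b). Otherwise, $A=C(z)$ for some $z\in Z$. By M\"obius invariance of the law of $\Gamma$ and Lemma~\ref{L:Inv}(b), it is enough to treat $A=C(0)$.

Consider the whole-plane ensemble. Let $\gamma=\gamma^1$, and let $T$ be the carpet obtained from the closed region bounded by $\gamma$ by removing the interiors of the outermost loops inside $\gamma$. One of these loops, say $\gamma'$, surrounds $0$. Let $\phi$ map the interior of $\gamma$ conformally onto $\D$, with $\phi(0)=0$ and $\phi'(0)>0$. It extends to a homeomorphism of the closures, and $\phi(T)$ is a ${\rm CLE}_\kappa$ carpet. We may therefore assume that $S=\phi(T)$. Then $C_0=\phi(\gamma)$ and $C(0)=\phi(\gamma')$.

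Now apply the inversion $\iota(z)=1/z$ to the ensemble. The loop $\iota(\gamma')$ surrounds $0$. The outermost loops inside it are $\iota(\gamma)$ and the images of the peripheral circles of $T$ other than $\gamma$ and $\gamma'$. So $\iota(T)$ is the carpet formed by $\iota(\gamma')$ and the outermost loops inside it. Let $\phi^*$ be the normalized conformal map of the interior of $\iota(\gamma')$ onto $\D$, and let $S^*=\phi^*(\iota(T))$.

By Theorem~\ref{T:KW}, for each rational $R$ the loop $\gamma^R$ of the inverted ensemble gives rise in this way to a ${\rm CLE}_\kappa$ carpet in $\D$. Almost surely, all these countably many carpets satisfy the conclusion of Proposition~\ref{P:Distinct}(b). Every loop around $0$ equals $\gamma^R$ for some rational $R$, since the maximum of $|z|$ is strictly monotone along the sequence of these loops. Hence $S^*$ satisfies that conclusion almost surely.

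The map $h=\phi^*\circ\iota\circ\phi^{-1}$ is a homeomorphism of $S$ onto $S^*$, and it takes $A=C(0)$ to the unit circle. It is conformal near each point of $S$ outside $C_0\cup A$, and both of these circles occur in $\fc$ and in $\fc'$. By Lemma~\ref{L:Inv}(b) and Proposition~\ref{P:Distinct}(b) for $S^*$,
$$
\Mod(\fc)=\Mod(h(\fc))\ne\Mod(h(\fc'))=\Mod(\fc').\qedhere
$$
\end{proof}

\subsection{Proof of Theorems~\ref{T:Main} and~\ref{T:General}}
Only assertion (1) remains. Let $f\colon S\to S$ belong to one of the classes in Theorem~\ref{T:General}, and let $\mathcal X$ be its finite set of exceptional circles. Suppose that $f(A)\ne A$ for some peripheral circle $A$. Put
$$
N=\left(\mathcal X\cup\{f^{-1}(A),\,C_0,\,f^{-1}(C_0)\}\right)\setminus\{A\},
$$
choose a peripheral circle $B\notin N\cup\{A\}$, and let $\fc=(A,B,N)$.

Since $f^{-1}(A)\ne A$, we have $f^{-1}(A)\in N$, that is, $A\in f(N)$. Both $C_0$ and $f^{-1}(C_0)$ occur in $\fc$, so $C_0$ occurs in $\fc$ and in $f(\fc)$. Proposition~\ref{P:Reroot} gives $\Mod(\fc)\ne\Mod(f(\fc))$. On the other hand, every circle of $\mathcal X$ occurs in $\fc$, and so the two moduli are equal by Lemma~\ref{L:Inv}.

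This contradiction shows that $f$ maps every peripheral circle to itself. Each point of $S$ is the limit of a sequence of peripheral circles whose diameters tend to $0$. Therefore $f$ is the identity.\qed

\subsection{Proof of Corollary~\ref{C:Nested}}
The nested ensemble is built from countably many independent ${\rm CLE}_\kappa$ carpets $S_w$ and conformal maps $\phi_w$ of $\D$ onto $\D$ or onto the interior of a loop. Its loops are the peripheral circles of the carpets $\phi_w(S_w)$, other than the unit circle.

A quasiconformal homeomorphism $f$ of $\D$ extends to $\overline\D$. If it permutes the loops, it preserves their nesting, and so it maps each $\phi_w(S_w)$ onto some $\phi_{w'}(S_{w'})$. The homeomorphism $\phi_{w'}^{-1}\circ f\circ\phi_w$ of $S_w$ onto $S_{w'}$ is locally quasisymmetric off the unit circle. By Theorem~\ref{T:General}(a), we have $w'=w$, and this map is the identity. Thus $f$ fixes every loop pointwise.

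The conformal radii of the successive loops around a given point are products of independent, identically distributed factors less than $1$, so they tend to $0$. Hence the union of the loops is dense in $\D$, and $f$ is the identity.\qed

\end{document}
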